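# Wolff potentials and the Sobolev regularity of $m$-subharmonic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Sobolev regularity of $m$-subharmonic functions in $\mathbb C^n$ for $2\le m<n$. First, the gradient of every such function is locally in weak $L^2$, which is best possible. Second, all such functions lie in $W^{s,q}_{\rm loc}$ exactly when $s<\min\{2/q,\ 2n/q-2(n-m)/m\}$, and the same range holds on Hermitian manifolds. The case $s=0$ is the recently proved integrability conjecture of Błocki. The method uses intermediate positivity cones and Wolff potentials, which also appear in conformal geometry [LMQZ]. It also shows that the singularities are at most logarithmic outside a set of Hausdorff dimension $2n-2m$.

## 1. Introduction

Nonlinear potential theory turns a pointwise condition on second derivatives into control of singularities. For $k$-convex functions in $\mathbb R^n$, Trudinger and Wang [TW] used the $p$-Laplacian to prove the sharp regularity $W^{1,q}_{\rm loc}$, $q<nk/(n-k)$. Labutin [La] extended to these functions the Wolff potential estimates of [KM]; see [He, LMZ] for recent gradient versions. In conformal geometry, Liu, Ma, Qing and Zhong [LMQZ] combined an intermediate positivity cone with Wolff potentials to bound the dimension of singular sets. We use the same cone and a Wolff type potential for the complex Hessian and obtain the complex counterpart of the theorem of Trudinger and Wang. Throughout, $2\le m<n$ and $\Omega\subset\mathbb C^n$ is a domain.

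### 1.1. Sobolev regularity of $m$-subharmonic functions

For a Hermitian matrix $A$, let $\sigma_j(A)$ be the $j$-th elementary symmetric function of its eigenvalues, and put
$$\bar\Gamma_m=\{A:\ \sigma_1(A)\ge0,\dots,\sigma_m(A)\ge0\}.$$
A subharmonic function $u\not\equiv-\infty$ is *$m$-subharmonic* if the complex Hessians of its mollifications take values in $\bar\Gamma_m$. The two basic examples are
$$\log|z_1|\qquad\text{and}\qquad-|z|^{-\gamma},\quad \gamma=\frac{2(n-m)}m.\tag{1.1.1}$$

Błocki [B] proved that $m$-subharmonic functions are in $L^q_{\rm loc}$ for $q<n/(n-m)$, and conjectured that this holds for $q<nm/(n-m)$. After partial results in [DK, ÅC, F], the conjecture was proved in [OI], also on Hermitian manifolds.

The corresponding problem for the gradient has a classical answer only at the two ends. The range is $q<2n/(2n-1)$ for subharmonic functions and $q<2$ for plurisubharmonic functions [Hö]. In between, one can combine [OI] with the local integrability of $|\nabla u|^2|u|^{-1-\varepsilon}$ for negative subharmonic $u$. This gives
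$$\nabla u\in L^q_{\rm loc}\qquad\text{for } q<\frac{2nm}{nm+n-m}.$$
That exponent is always below $2$, and for $m=2$ it tends to $4/3$ as $n\to\infty$. To our knowledge the optimal exponent was not known for any $2\le m<n$. It turns out not to depend on $m$ or $n$.

**Theorem 1.1.1.** *For each compact $K\subset\Omega$ there is a constant $C$ such that every $m$-subharmonic $u\in L^1(\Omega)$ satisfies*
$$|\{x\in K:\ |\nabla u(x)|>\lambda\}|\le C\lambda^{-2}\|u\|^2_{L^1(\Omega)}\qquad\text{for all }\lambda>0.$$
*In particular, every $m$-subharmonic function belongs to $W^{1,q}_{\rm loc}$ for all $q<2$.*

The function $\log|z_1|$ shows that weak $L^2$ cannot be replaced by $L^2$. On the full Sobolev–Slobodeckij scale, the examples (1.1.1) are the only obstructions.

**Theorem 1.1.2.** *Let $s\ge0$ and $1\le q<\infty$. All $m$-subharmonic functions on $\Omega$ belong to $W^{s,q}_{\rm loc}(\Omega)$ if and only if*
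$$s<\min\Big\{\frac2q,\ \frac{2n}q-\gamma\Big\}.\tag{1.1.2}$$
*In this range the $W^{s,q}$ norm on a relatively compact ball is at most $C\|u\|_{L^1(\Omega)}$.*

The case $s=0$ is the theorem of [OI], which our proof does not use. Theorem 5.2.1 extends the estimate to Hermitian manifolds.

The same method bounds the size of the set where $u$ is more singular than a plurisubharmonic function can be. Let $M(x,r)$ be the mean of $u$ over $\partial B(x,r)$.

**Theorem 1.1.3.** *Let $u$ be $m$-subharmonic. Outside a set of Hausdorff dimension at most $2n-2m$, the classical Lelong number $\lim_{r\to0}M(x,r)/\log r$ exists and is finite. The bound $2n-2m$ is attained.*

This is not the $m$-Lelong number of [HL, BG], which is normalized by $r^{-\gamma}$. Lelong numbers along submanifolds are studied in [CM].

### 1.2. The Wolff potentials and Hessian masses

The cone used in [LMQZ] is
$$\mathcal A^{(p)}=\{A:\ \operatorname{tr}A+(p-2)\lambda_{\min}(A)\ge0\}.$$
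It contains $\bar\Gamma_m$ when
$$p-1=\frac{m(n-1)}{n-m},\tag{1.2.1}$$
and we fix this value of $p$. Note that $p-1>m$ and $(p-1)\gamma=2n-2$. The two bounds in (1.1.2) cross exactly at $q=p-1$.

In [LMQZ] the cone condition is tested in the gradient direction. This produces a $p$-superharmonic function, whose Wolff potential is then estimated away from a small set. Neither step applies here. The function $\log|z_1|$ is not $p$-subharmonic for any $p>2$. Moreover, the functions $\max(\log|z_1|,-T)$ have zero Hessian measure and bounded local $L^1$ norms, but take the value $-T$ at the origin. We therefore test the cone in the radial direction, and we build the potential from the Hessians of the averages of $u$.

Write $H=(u_{j\bar k})$ and $f=\operatorname{tr}H=\frac14\Delta u$. Let $u_r(x)$, $H_r(x)$ and $f_r(x)$ be the averages of $u$, $H$ and $f$ over $B(x,r)$. Set
$$\theta(x,r)=r^2f_r(x),\qquad w(x,r)=r^2\sigma_m(H_r(x))^{1/m}.$$
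For plurisubharmonic $u$, Lelong's theorem says that $\theta$ increases with $r$. A Wolff type potential controls the failure of this monotonicity.

**Theorem 1.2.1.** *There are $\beta\in(0,\frac12]$ and $C$, depending only on $n$ and $m$, such that if $u$ is $m$-subharmonic near $\overline{B(x,R)}$ and $0<r\le R$, then*
$$\sup_{r\le t\le R}\theta(x,t)\le C\theta(x,R)+C\Big(\int_r^Rw(x,t)^\beta\,\frac{dt}t\Big)^{1/\beta}.$$

The potential is in turn controlled by an inequality of Chern–Levine–Nirenberg type. The averages $u_r$ may be as large as $r^{-\gamma}$, yet only a power of a logarithm is lost.

**Theorem 1.2.2.** *There are $C$ and $N$, depending only on $n$ and $m$, such that if $u$ is $m$-subharmonic on $B(y,8R)$ and $0<r\le R$, then*
$$\operatorname{avg}_{B(y,R)}\sigma_m(H_r)\le C\log^N(2R/r)\,f_{8R}(y)^m.$$

### 1.3. Organization

Section 2 contains the properties of the cones and the radial monotonicity formula. Section 3 proves Theorems 1.2.1 and 1.2.2. Section 4 derives Theorems 1.1.1 and 1.1.2 from them. Section 5 proves Theorem 1.1.3 and treats Hermitian manifolds.

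## 2. $m$-subharmonic functions and intermediate positivity

We write $B_r=B(0,r)$, and $A(e)=\sum A_{j\bar k}e_j\bar e_k$ for a vector $e$. The norm $|A|$ is the Hilbert–Schmidt norm. The constants $C$ and $N$ may change from line to line. They never depend on $u$ or on the radii.

### 2.1. The cones $\bar\Gamma_m$ and $\mathcal A^{(p)}$

We use the following standard facts [G, B]. Let $A,A'\in\bar\Gamma_m$.

1. The set $\bar\Gamma_m$ is a convex cone containing the nonnegative matrices, and $\sigma_m^{1/m}$ is concave on it. Hence $\sigma_m(A+A')\ge\sigma_m(A)$.
2. We have $\sigma_m(A)^{1/m}\le\sigma_j(A)^{1/j}$ for $j\le m$. Also $|A|\le\operatorname{tr}A$, because $\sigma_2(A)\ge0$.
3. The derivative $\sigma_m'(A)$ is a nonnegative matrix of trace $(n-m+1)\sigma_{m-1}(A)$, and $\sigma_m'(A)\cdot A'\ge0$.
4. For smooth $v$, the matrix field $\sigma_m'((v_{j\bar k}))$ is divergence free in each index.

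By fact 2, the Hessian $H$ of any $m$-subharmonic function is a matrix valued measure. The next lemma goes back to [TW].

**Lemma 2.1.1.** *If $A\in\bar\Gamma_m$ and $|e|=1$, then $\operatorname{tr}A+(p-2)A(e)\ge0$.*

*Proof.* Take $e=(1,0,\dots,0)$ and $D=\operatorname{diag}(1-\frac nm,1,\dots,1)$. Since $\sigma_j(D)=\binom nj(1-\frac jm)$, we have $D\in\bar\Gamma_m$. A direct computation shows that $\sigma_m'(D)$ is a positive multiple of $\operatorname{diag}(p-1,1,\dots,1)$. Now apply fact 3. ∎

### 2.2. Averages and radial monotonicity

If $B(y,t)\subset B(x,r)$, then $r^{2n}H_r(x)-t^{2n}H_t(y)\in\bar\Gamma_m$. Hence
$$\theta(y,t)\le(r/t)^{2n-2}\theta(x,r),\qquad w(y,t)\le(r/t)^{2n-2}w(x,r).\tag{2.2.1}$$
By fact 2, we also have $w\le\theta$.

We prove the estimates for smooth $u$. They extend to all $m$-subharmonic functions by mollification. Indeed, the averages over a ball converge whenever the measure $f$ does not charge its boundary, they obey the bounds (2.2.1), and they are left continuous in the radius.

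**Lemma 2.2.1.** *Let $u$ be smooth and $m$-subharmonic, fix $x$, and put $e=(z-x)/|z-x|$. Then:*

(a) *$\theta=\frac n2\,r\,\partial_rM$ and $r\,\partial_r\theta=2nr^2\operatorname{avg}_{\partial B(x,r)}H(e)$;*

(b) *$r^\gamma\theta(x,r)$ is nondecreasing in $r$;*

(c) *$0\le r\,\partial_ru_r(x)\le2\theta(x,r)$.*

*Proof.* The first identity in (a) is the divergence theorem. Averaging $u$ over the unitary group shows that the spherical means of $H(e)$ and $f$ are
$$\tfrac14\big(M''+\tfrac1rM'\big)\qquad\text{and}\qquad\tfrac14\big(M''+\tfrac{2n-1}rM'\big).$$
This gives the second identity. By Lemma 2.1.1 the mean of $f+(p-2)H(e)$ is nonnegative, which says that $(p-1)r\theta'+2(n-1)\theta\ge0$. This is (b). Finally,
$$r\,\partial_ru_r=2n(M-u_r)=4\int_0^r\theta(x,t)(t/r)^{2n}\,\frac{dt}t,$$
and (c) follows from (2.2.1). ∎

Part (b) is the known monotonicity behind $m$-Lelong numbers [HL, BG].

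### 2.3. Segments in the boundary of the cone

Put $\lambda^-(A)=\max\{0,-\lambda_{\min}(A)\}$, and let $\mathcal K=\{A\in\bar\Gamma_m:\operatorname{tr}A=1\}$. This set is compact. The qualitative part of the next lemma is contained in Renegar's description of derivative cones [R]; we include a short proof.

**Lemma 2.3.1.** *There are $\beta\in(0,\frac12]$ and $C$ such that, for all $A,A_0\in\mathcal K$,*
$$\big(\lambda^-(A)+\lambda^-(A_0)\big)|A-A_0|\le C\sigma_m(A+A_0)^{2\beta/m}.$$

*Proof.* Suppose that $A\ne A_0$ and $\sigma_m(A+A_0)=0$. We claim that both matrices are nonnegative. By concavity, $\sigma_m$ vanishes on the segment joining them, and hence on the whole line $\ell$ through them.

Let $X$ be an endpoint of the compact segment $\ell\cap\mathcal K$. If $\sigma_{m-1}(X)>0$, then $\sigma_j(X)>0$ for all $j<m$ by fact 2. All points of $\ell$ near $X$ would then lie in $\mathcal K$, which is impossible. So $\sigma_{m-1}(X)=\sigma_m(X)=0$.

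It follows that the $(n-m)$-th derivative of the real-rooted polynomial $\det(tI+X)$ has a multiple root at $0$. A multiple root of the derivative of a real-rooted polynomial is a root of that polynomial. Applying this repeatedly gives $\sigma_j(X)=0$ for all $j\ge m-1$. Thus every $\sigma_j(X)$ is nonnegative, and $X\ge0$. Both endpoints are nonnegative matrices, which proves the claim.

We now use the Łojasiewic inequality [BCR, §2.6]: if $g,h$ are continuous semialgebraic functions on a compact semialgebraic set and $h$ vanishes wherever $g$ does, then $|h|^J\le C|g|$ for some integer $J$. By the claim it applies on $\mathcal K\times\mathcal K$, with $g=\sigma_m(A+A_0)$ and $h$ the left side of the lemma. We may take $J\ge m$, and we put $\beta=m/(2J)$. ∎

## 3. The Wolff potentials and Hessian masses

### 3.1. The pointwise estimate

Fix a nonnegative $\psi\in C_c^\infty(\frac12,1)$ with $\int\psi(t)\,dt/t=1$, and put
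$$\vartheta(x,r)=\int\psi(t)\,\theta(x,rt)\,\frac{dt}t.$$
By (2.2.1), we have $\theta(x,r/2)\le C\vartheta(x,r)$ and $\vartheta(x,r)\le C\theta(x,r)$.

**Lemma 3.1.1.** *For smooth $m$-subharmonic $u$,*
$$r\,\partial_r\vartheta(x,r)\ge-C\,\theta(x,r)^{1-\beta}w(x,r)^\beta.$$

*Proof.* The inequality is trivial if $\theta(x,r)=0$. Otherwise we normalize $x=0$, $r=1$ and $f_1(0)=1$. By Lemma 2.2.1(a), the left side equals
$$\int\phi\,H(e)\,dV,\qquad e=z/|z|,$$
where $\phi\ge0$ is a fixed smooth radial function supported in $\{\frac12<|z|<1\}$.

Put $A_0=H_1(0)$ and $\eta=\sigma_m(A_0)^{\beta/m}$. We must show that $\int\phi H(e)\ge-C\eta$. Let $\nu$ be the probability measure $f\,dV/|B_1|$ on $B_1$, and let $A=H/f$ where $f>0$. Then $\int A\,d\nu=A_0$. The function $\sigma_m^{2\beta/m}$ is concave on $\bar\Gamma_m$, so Lemma 2.3.1 and Jensen's inequality give
$$\int\big(\lambda^-(A)+\lambda^-(A_0)\big)|A-A_0|\,d\nu\le C\eta^2.\tag{3.1.1}$$

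*Case 1: $\lambda^-(A_0)\le\eta$.* Since $\lambda^-(A)\le\eta+|A-A_0|$, inequality (3.1.1) gives
$$\int\lambda^-(A)^2\,d\nu\le\eta\int\lambda^-(A)\,d\nu+C\eta^2.$$
Hence $\int\lambda^-(A)\,d\nu\le C\eta$. This suffices, because $H(e)\ge-f\lambda^-(A)$.

*Case 2: $\lambda^-(A_0)>\eta$.* Now (3.1.1) shows that $E=H-fA_0$ satisfies $\int_{B_1}|E|\le C\eta$. After a unitary rotation, $A_0=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$ with $|\lambda_1|\ge|\lambda_k|$ for all $k$. Since $\operatorname{tr}A_0=1$,
$$A_0(e)=|e_1|^2+\sum_{k\ge2}\lambda_k\big(|e_k|^2-|e_1|^2\big).$$
It therefore suffices to show that, for $k\ge2$,
$$\Big|\lambda_k\int f\phi\,\big(|e_k|^2-|e_1|^2\big)\Big|\le C\eta.\tag{3.1.2}$$

Write $\partial_j=\partial/\partial z_j$. For $j\ne l$, the identity $\partial_ju_{l\bar l}=\partial_lu_{j\bar l}$ reads $\lambda_l\,\partial_jf=\partial_lE_{j\bar l}-\partial_jE_{l\bar l}$. Hence
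$$\Big|\lambda_l\int f\,\partial_jg\Big|\le C\eta\,\|\nabla g\|_\infty\qquad\text{for } g\in C_c^\infty(B_1),\ j\ne l.\tag{3.1.3}$$
Choose a radial $\chi\in C_c^\infty(B_1)$ whose derivative with respect to $|z|^2$ is $\phi/|z|^2$. Then
$$\phi\,\big(|e_k|^2-|e_1|^2\big)=\partial_k(z_k\chi)-\partial_1(z_1\chi).$$
For the first term, apply (3.1.3) with $(j,l)=(k,1)$ and use $|\lambda_k|\le|\lambda_1|$. For the second, apply it with $(j,l)=(1,k)$. This proves (3.1.2). ∎

*Proof of Theorem 1.2.1.* Put
$$\Theta=\sup_{r\le t\le R}\theta(x,t),\qquad I=\int_r^Rw(x,t)^\beta\,\frac{dt}t.$$
For $r\le t\le R/2$, integrating Lemma 3.1.1 gives
$$\theta(x,t)\le C\vartheta(x,2t)\le C\vartheta(x,R)+C\Theta^{1-\beta}I.$$
For $t\ge R/2$ we have $\theta(x,t)\le C\theta(x,R)$. Thus $\Theta\le C\theta(x,R)+C\Theta^{1-\beta}I$, and Young's inequality finishes the proof. ∎

The scales at which $w$ is much smaller than $\theta$ can be discarded at a logarithmic cost.

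**Corollary 3.1.1.** *For $a\ge1$ and $b>0$ there are $C$ and $N$ such that, with $L=\log(2R/r)$,*
$$\sup_{r\le t\le R}\theta(x,t)^a\le C\theta(x,R)^a+CL^N\int_r^R\frac{w(x,t)^{a+b}}{\theta(x,t)^b}\,\frac{dt}t.$$
*The integrand is taken to be $0$ where $\theta=0$.*

*Proof.* By Hölder's inequality, $I^{a/\beta}\le L^{a/\beta-1}\int_r^Rw^a\,dt/t$. For any $\kappa>0$,
$$w^a\le\kappa^a\theta^a+\kappa^{-b}w^{a+b}\theta^{-b}.$$
In the bound for $\Theta^a$ given by Theorem 1.2.1, the first term contributes at most $CL^{a/\beta}\kappa^a\Theta^a$. Take $\kappa=cL^{-1/\beta}$ with $c$ small, and absorb this contribution in the left side. ∎

### 3.2. The key estimate of the Hessian masses

*Proof of Theorem 1.2.2.* We argue by induction on $m$. For $m=1$ the inequality follows from Fubini's theorem. Let $m\ge2$ and assume it for $m-1$; this case applies to $u$ because $\bar\Gamma_m\subset\bar\Gamma_{m-1}$.

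Normalize $y=0$, $R=1$ and $f_8(0)\le1$, and write $L=\log(2/r)$. Adding $|z|^2$ to $u$ does not decrease $\sigma_m(H_r)$. So we may assume that $H-I\in\bar\Gamma_m$ and $f_8(0)\le1+n$, where $I$ now denotes the identity matrix.

**Step 1: Integration by parts.** Take $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. Put $A_\tau=\tau H_r+(1-\tau)H_1$ for $0\le\tau\le1$. This is the Hessian of $\tau u_r+(1-\tau)u_1$. By fact 4,
$$\frac d{d\tau}\int\zeta\,\sigma_m(A_\tau)=\int(u_r-u_1)\ \sigma_m'(A_\tau)\cdot(\zeta_{j\bar k}).$$
On $B_2$ we have $|H_1|\le C$ and $H_r-I\in\bar\Gamma_m$. Hence $CH_r-A_\tau\in\bar\Gamma_m$ for a large $C$. By facts 1 and 3, $|\sigma_m'(A_\tau)|\le C\sigma_{m-1}(H_r)$. Therefore
$$\int_{B_1}\sigma_m(H_r)\le C+C\int_{B_2}|u_r-u_1|\,\sigma_{m-1}(H_r).$$

By Lemma 2.2.1(c) and Corollary 3.1.1 with $a=1$, $b=m-1$, we have on $B_2$
$$|u_r-u_1|\le2L\sup_{r\le t\le1}\theta(\cdot,t)\le CL^N\Big(1+\int_r^1\frac{\sigma_m(H_t)}{f_t^{m-1}}\,t\,dt\Big).$$
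Covering $B_2$ by balls of radius $\frac12$ and using the induction hypothesis gives $\int_{B_2}\sigma_{m-1}(H_r)\le CL^N$. (For $r>\frac12$ this is trivial.)

**Step 2: Cancelling the denominator.** We claim that, for $r\le t\le1$,
$$\int_{B_2}\frac{\sigma_m(H_t)}{f_t^{m-1}}\,\sigma_{m-1}(H_r)\le CL^N\int_{B_3}\sigma_m(H_{2t}).\tag{3.2.1}$$

If $t<9r$, then $\sigma_{m-1}(H_r)\le f_r^{m-1}\le Cf_t^{m-1}$ and $\sigma_m(H_t)\le C\sigma_m(H_{2t})$ pointwise, so the claim holds.

If $t\ge9r$, put $\rho=t/9$. Cover $B_2$ with bounded overlap by balls $B(y,\rho)$ with $y\in B_2$. For $x,x'\in B(y,\rho)$,
$$B(y,8\rho)\subset B(x,t)\subset B(x',2t).$$
So (2.2.1) gives $f_t(x)\ge cf_{8\rho}(y)$ and $\sigma_m(H_t(x))\le C\sigma_m(H_{2t}(x'))$. By the induction hypothesis,
$$\operatorname{avg}_{B(y,\rho)}\sigma_{m-1}(H_r)\le CL^Nf_{8\rho}(y)^{m-1}.$$
Thus the integral over $B(y,\rho)$ on the left of (3.2.1) is at most $CL^N\int_{B(y,\rho)}\sigma_m(H_{2t})$. Summing over the balls proves the claim.

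Steps 1 and 2 together give
$$\int_{B_1}\sigma_m(H_r)\le CL^N\Big(1+\int_r^1t\int_{B_3}\sigma_m(H_{2t})\,dV\,dt\Big).\tag{3.2.2}$$

**Step 3: Bootstrapping.** For an integer $a\ge1$, let $(P_a)$ be the statement of the theorem with $(R/r)^a$ in place of $\log^N(2R/r)$. Since $\sigma_m(H_r)\le f_r^m$, the statement $(P_{2nm})$ is true.

Assume $(P_a)$. Covering $B_3$ by balls of radius $\frac12$ gives $\int_{B_3}\sigma_m(H_{2t})\le Ct^{-a}$ for $t\le\frac14$, and this bound is trivial for $\frac14\le t\le1$. If $a\ge2$, the right side of (3.2.2) is then at most $CL^{N+1}r^{2-a}\le Cr^{1-a}$, so $(P_{a-1})$ holds. After finitely many steps we reach $(P_1)$. For $a=1$, the right side of (3.2.2) is at most $CL^N$. ∎

## 4. Applications to Sobolev regularity

### 4.1. Integrability of the density

**Theorem 4.1.1.** *Let $u$ be $m$-subharmonic on $B_8$ with $f_8(0)\le1$, and let $0<r\le\frac12$. Then*
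$$\int_{B_1}\theta(x,r)^q\,dx\le\begin{cases}Cr^2,&1\le q<p-1,\\[2pt] Cr^{2n-q\gamma}\log^N(2/r),&q\ge p-1,\end{cases}$$
*where $C$ and $N$ depend only on $n$, $m$ and $q$.*

*Proof.* Assume that $u$ is smooth. Write $d\mu=f\,dV$ and $L_t=\log(2/t)$. For $0<t\le1$, Lemma 2.2.1(b) and Theorem 1.2.2 give
$$w(x,2t)\le\theta(x,2t)\le Ct^{-\gamma}\ \text{ on }B_3,\qquad\int_{B_3}w(x,2t)^m\,dx\le Ct^{2m}L_t^N.\tag{4.1.1}$$

**Step 1: The critical exponent.** If $z,x\in B(y,t/2)$, then $B(y,t/2)\subset B(z,t)\subset B(x,2t)$. Hence $w(z,t)\le Cw(x,2t)$, and
$$\int_{B(y,t/2)}\frac{d\mu(z)}{\theta(z,t)}\le Ct^{2n-2}.$$
Covering $B_2$ by such balls with bounded overlap gives, for each $a>0$,
$$\int_{B_2}\frac{w(z,t)^a}{\theta(z,t)}\,d\mu(z)\le Ct^{-2}\int_{B_3}w(x,2t)^a\,dx.$$
Since $(p-1-m)\gamma=2m-2$, the bounds (4.1.1) yield
$$\int_{B_2}\frac{w(z,t)^m}{\theta(z,t)}\,d\mu\le Ct^{2m-2}L_t^N,\qquad\int_{B_2}\frac{w(z,t)^{p-1}}{\theta(z,t)}\,d\mu\le CL_t^N.\tag{4.1.2}$$
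Apply Corollary 3.1.1 with $a=p-2$, $b=1$ and $R=1$, and integrate against $\mu$. By the second bound in (4.1.2),
$$\int_{B_2}\theta(z,t)^{p-2}\,d\mu(z)\le CL_t^N.\tag{4.1.3}$$

**Step 2: Removing the logarithm below the critical exponent.** Note that $1\le m/2<p-2$. By the Cauchy–Schwarz inequality, (4.1.2) and (4.1.3),
$$\int_{B_2}w^{m/2}\,d\mu\le\Big(\int_{B_2}\frac{w^m}\theta\,d\mu\Big)^{1/2}\Big(\int_{B_2}\theta\,d\mu\Big)^{1/2}\le Ct^{m-1}L_t^N.$$
Since $w\le\theta$, we also have $\int_{B_2}w^{p-2}\,d\mu\le CL_t^N$. By interpolation, for each $a\in[m/2,p-2)$ there is $\delta>0$ such that
$$\|w(\cdot,t)\|_{L^a(B_2,\mu)}\le Ct^\delta.$$
By Minkowski's inequality, the full potential $\int_0^1w(\cdot,t)^\beta\,dt/t$ has bounded norm in $L^{a/\beta}(B_2,\mu)$. Theorem 1.2.1 now gives
$$\int_{B_2}\ \sup_{0<t\le1}\theta(z,t)^a\,d\mu(z)\le C.\tag{4.1.4}$$
Since $\mu(B_2)\le C$, this holds for all $0\le a<p-2$.

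**Step 3: Conclusion.** Write one factor $\theta(x,r)$ as $r^2\mu(B(x,r))/|B_r|$. Fubini's theorem and (2.2.1) give
$$\int_{B_1}\theta(x,r)^q\,dx\le Cr^2\int_{B_2}\theta(z,2r)^{q-1}\,d\mu(z).$$
Use (4.1.4) if $q<p-1$, and (4.1.3) if $q=p-1$. For $q>p-1$, use in addition $\theta\le Cr^{-\gamma}$ and the identity $2-(q-p+1)\gamma=2n-q\gamma$. ∎

### 4.2. Proofs of the regularity theorems

By covering and scaling, we may assume that $u$ is $m$-subharmonic on $B_9$ with $\|u\|_{L^1(B_9)}\le1$, and it suffices to estimate $u$ on $B_1$. Testing $\Delta u$ against a cutoff function gives $f_8(0)\le C$.

Let $\varphi$ be a smooth radial mollifier supported in $B_1$, and put $\varphi_r(z)=r^{-2n}\varphi(z/r)$. By Newton's theorem, $\varphi_{1/2}-\varphi=\Delta G$ for some $G\in C_c^\infty(B_1)$. Hence
$$d_r:=u*\varphi_{r/2}-u*\varphi_r=\big(r^{2-2n}G(\cdot/r)\big)*\Delta u.$$
It follows that
$$u=u*\varphi_{1/2}+\sum_{r=2^{-j},\ j\ge1}d_r,\qquad|\nabla^id_r|\le Cr^{-i}\theta(\cdot,r)\quad(i=0,1,2).\tag{4.2.1}$$
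The first term is bounded in $C^2(\bar B_1)$. All norms below are taken on $B_1$.

*Proof of Theorem 1.1.1.* Fix $q\in(2,p-1)$, which is possible because $p-1>m\ge2$. By (4.2.1) and Theorem 4.1.1,
$$\|\nabla d_r\|_{L^1}\le Cr,\qquad\|\nabla d_r\|_{L^q}\le Cr^{2/q-1}.$$
For $\lambda\ge1$, write $\nabla u=g+h$, where $g$ is the sum of the $\nabla d_r$ with $r\le1/\lambda$. Summing geometric series gives $\|g\|_{L^1}\le C\lambda^{-1}$ and $\|h\|_{L^q}\le C\lambda^{1-2/q}$. By Chebyshev's inequality,
$$|\{|\nabla u|>\lambda\}\cap B_1|\le C\lambda^{-1}\|g\|_{L^1}+C\lambda^{-q}\|h\|_{L^q}^q\le C\lambda^{-2}.$$
For $\lambda<1$ the bound is trivial. ∎

*Proof of Theorem 1.1.2.* Let $s_q$ be the minimum in (1.1.2). It equals $2/q$ for $q\le p-1$ and $2n/q-\gamma$ for $q\ge p-1$. Let $0\le s<s_q$, so that $s<2$. Interpolating between $L^q$ and $W^{2,q}$ gives
$$\|d_r\|_{W^{s,q}}\le Cr^{-s}\|\theta(\cdot,r)\|_{L^q}\le Cr^{s_q-s}\log^N(2/r).$$
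This is summable over dyadic $r$, which proves sufficiency.

For necessity, assume $B_1\subset\Omega$. The $q$-th power of the top order seminorm of $W^{s,q}$ is superadditive over disjoint balls.

For $-|z|^{-\gamma}$, take one ball of radius $2^{-j-2}$ centered on $\{|z|=2^{-j}\}$ for each $j$. By scaling, it contributes $c\,2^{j(sq+\gamma q-2n)}$. The sum over $j$ diverges if $s\ge2n/q-\gamma$.

For $\log|z_1|$ and $s>0$, take about $2^{j(2n-2)}$ disjoint balls of radius $2^{-j-2}$ centered on $\{z_1=2^{-j}\}$. Each contributes $c\,2^{j(sq-2n)}$. The total diverges if $s\ge2/q$. ∎

## 5. Singular sets and Hermitian manifolds

### 5.1. On Lelong numbers

*Proof of Theorem 1.1.3.* We may assume that $u$ is defined on $B_8$, and consider only $x\in B_1$. Let $S$ be the set of those $x$ for which $\int_0^1w(x,t)^\beta\,dt/t=\infty$.

**Step 1: The size of $S$.** Fix $\delta>0$. For $t=2^{-j}$ put $E_j=\{x\in B_1:w(x,t)>t^\delta\}$. If $x\in E_j$, then $w(\cdot,2t)\ge ct^\delta$ on $B(x,t)$. By (4.1.1), a $2t$-separated subset of $E_j$ has at most $Ct^{2m-2n-m\delta}L_t^N$ points. Hence $\limsup_jE_j$ has Hausdorff dimension at most $2n-2m+m\delta$. This set contains $S$, by (2.2.1). Letting $\delta\to0$ gives $\dim_{\mathcal H}S\le2n-2m$.

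**Step 2: Existence of the limit.** Let $x\notin S$. By Theorem 1.2.1, $\theta(x,\cdot)$ is bounded on $(0,1]$. By Lemma 3.1.1, in integrated form, the bounded function
$$\vartheta(x,r)+C\int_0^r\theta^{1-\beta}w^\beta\,\frac{dt}t$$
is nondecreasing in $r$. So $\vartheta(x,r)$ has a finite limit $\vartheta_0$ as $r\to0$. By Lemma 2.2.1(a),
$$M(x,r)=M(x,1)-\frac2n\int_r^1\theta\,\frac{dt}t=-\frac2n\int_r^1\vartheta\,\frac{dt}t+O(1).$$
Hence $M(x,r)/\log r\to2\vartheta_0/n$.

**Step 3: Sharpness.** First let $n=m+1$, so that $\gamma=2/m$. Write $z=(z',z_n)$. Let $\chi\in C_c^\infty(B_1)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. For $0<\rho\le1$, put $\Lambda_\rho=\{0\}\times2\rho(\mathbb Z+i\mathbb Z)$ and
$$g_\rho(z)=\log(|z'|^2+\rho^2)-c\sum_{y\in\Lambda_\rho}\chi\Big(\frac{z-y}\rho\Big)\Big|\frac{z-y}\rho\Big|^{-\gamma}.$$
The Hessian of $\log(|z'|^2+1)$ is nonnegative of rank $m$. On $\{|z'|\le1\}$ it therefore stays in a compact subset of the interior of $\bar\Gamma_m$. By scaling, $g_\rho$ is $m$-subharmonic for a small $c>0$ independent of $\rho$. These functions are bounded in $L^1_{\rm loc}$ and locally uniformly bounded above. So $u=\sum_j2^{-j}g_{\rho_j}$ is $m$-subharmonic for any sequence $\rho_j$.

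Put $r_j=\rho_j^{1+1/j}$. Let $F$ be the set of $x\in B_1\cap\{z'=0\}$ that lie within $r_j$ of $\Lambda_{\rho_j}$ for every $j$. If $\rho_j$ decreases fast enough, then for $x\in F$ and all large $j$,
$$\sup_{B(x,r_j)}u\le C-c\,2^{-j}\big(2\rho_j^{1/j}\big)^{-\gamma}\le-j\log(1/r_j).$$
So $u$ has no finite Lelong number at any point of $F$. For such a sequence, $F$ contains a product of two Cantor sets of dimension one [Fa, Examples 4.6 and 4.7], and hence has dimension $2$. For $n>m+1$, regard $u$ as independent of the remaining variables. The exceptional set then has dimension $2n-2m$. ∎

### 5.2. On Hermitian manifolds

Averaging does not preserve the cone when the metric varies. However, Theorem 4.1.1 at one fixed scale is stable under perturbation, and it can be iterated.

**Theorem 5.2.1.** *Let $(X,\omega)$ be a Hermitian manifold of dimension $n$, let $\alpha$ be a smooth real $(1,1)$-form, and let $V\Subset U\Subset X$ be open sets with $V$ smoothly bounded. Suppose that $(s,q)$ satisfies (1.1.2). If $u\in C^\infty(U)$ and $\alpha+i\partial\bar\partial u$ lies in the cone $\bar\Gamma_m$ defined by $\omega$ at each point, then*
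$$\|u\|_{W^{s,q}(V)}\le C\big(1+\|u\|_{L^1(U)}\big),$$
*with $C$ independent of $u$. The same holds for $L^1$ limits of such functions. In particular, their gradients are locally in $L^q$ for all $q<2$.*

*Proof.* We work in a coordinate chart. Adding a multiple of $|z|^2$ to $u$ reduces the problem to $\alpha=0$, and we normalize $\|u\|_{L^1}\le1$. Since $|H|\le C\operatorname{tr}_\omega H$, integration by parts bounds $\int|H|$ on compact sets. Put
$$\theta^*(x,r)=r^2\operatorname{avg}_{B(x,r)}|H|.$$

**Step 1: One scale.** Let $\omega_0$ range over a compact family of constant metrics. Theorem 4.1.1, a linear change of variables and a covering show that, for $\omega=\omega_0$ and all small $\rho$,
$$\int_{B_1}\theta^*(x,\rho)^{p-1}dx\le C_1\rho^2\log^N(1/\rho)\,\theta^*(0,2)^{p-1}.\tag{5.2.1}$$
We claim that (5.2.1) persists, with a larger $C_1$ independent of $\rho$, whenever $\omega$ is within some $\delta(\rho)>0$ of the family on $B_2$.

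Suppose not. Then there are metrics $\omega_j\to\omega_0$ and functions $u_j$ with $\theta_j^*(0,2)=1$ that violate the claim for a fixed $\rho$. A subsequence of their Hessians $H^{(j)}$ converges weakly on $B_2$. The limit is a closed current with values in the cone of $\omega_0$, so it is the Hessian of a function to which (5.2.1) applies. For large $j$ we have $|H^{(j)}|\le C\operatorname{tr}_{\omega_0}H^{(j)}$. Therefore
$$\limsup_j\theta_j^*(x,\rho)\le C\theta^*_\infty(x,2\rho),$$
with $C$ independent of $\rho$. Since the $\theta_j^*(\cdot,\rho)$ are uniformly bounded on $B_1$, Fatou's lemma gives a contradiction.

**Step 2: Iteration.** Fix $\varepsilon>0$. For fixed $\rho$, the claim applies on every ball of sufficiently small radius $t$, after rescaling. Integrate it over the centers of these balls. If $\rho$ was chosen small enough in terms of $\varepsilon$, we obtain
$$\int_K\theta^*(x,\rho t)^{p-1}dx\le(\rho/2)^{2-\varepsilon}\int_{K+B_t}\theta^*(y,2t)^{p-1}dy$$
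for all compact $K$ in a fixed compact part of the chart and all small $t$. On iterating, the enlargements of $K$ form a geometric series. Hence
$$\int_K\theta^*(x,r)^{p-1}dx\le Cr^{2-\varepsilon}.$$
As in (2.2.1), $\theta^*(x,r)\le C\theta^*(y,2r)$ for $y\in B(x,r)$. So this estimate also gives $\theta^*\le Cr^{-\gamma-\varepsilon}$. Moreover, $\int_K\theta^*\le Cr^2$ by Fubini's theorem. Interpolating among these three bounds gives
$$\|\theta^*(\cdot,r)\|_{L^q(K)}\le Cr^{s_q-\varepsilon}.$$
Since $|\Delta u|\le C|H|$, the decomposition (4.2.1) holds with $\theta^*$ in place of $\theta$. We conclude as in the proof of Theorem 1.1.2. ∎
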